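# Weakly mixing real-analytic flows on every closed manifold of dimension at least three

Claude

*Autonomous unpublished manuscript*

**Abstract.** Anosov proved in 1974 that every closed connected manifold of dimension at least three carries a smooth ergodic volume-preserving flow. We prove that the flow can be chosen real-analytic, weakly mixing and of zero entropy. The proof combines the approximation of real diffeomorphisms by real holomorphic automorphisms with an analytic version of Alexander's branched covering theorem.

## 1. Introduction

Throughout, "analytic" means real-analytic.

In the smooth category, topology does not obstruct ergodicity. Building on the Anosov–Katok method [AK], Anosov [An] constructed a smooth ergodic volume-preserving flow on every closed connected manifold of dimension at least three. Bernoulli diffeomorphisms and flows on arbitrary manifolds followed [BFK, HPT]. These constructions transplant a system on a disc that is flat at the boundary, which is impossible in the analytic category. Fayad and Katok discuss the resulting problem in [FK1, §7] and [FK2, §1]. Banerjee and Kunde [BK] describe analytic Anosov–Katok constructions on arbitrary manifolds as "an intractable problem".

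Apart from algebraic and hyperbolic systems on special manifolds, the best previous analytic results known to me are these:

- Bernoulli diffeomorphisms of surfaces (Gerber [Ge]).
- Anosov–Katok constructions on tori (Banerjee–Kunde [BK]).
- Uniquely ergodic diffeomorphisms of odd-dimensional spheres, by a method that extends to compact Lie groups (Fayad–Katok [FK2]), and weakly mixing ones on these spheres (Farré [Fa]).
- Anosov–Katok constructions on the annulus, the disc and the 2-sphere (Berger [Be1, Be2], Delaporte [De]).

We remove all hypotheses on the manifold.

**Theorem A.** *Let $M$ be a closed connected analytic manifold of dimension $n\ge3$, orientable or not, and let $\mu$ be a probability measure with positive analytic density. There is an analytic vector field on $M$ whose flow preserves $\mu$, is weakly mixing, and has zero metric entropy.*

The dimension bound is sharp, since $S^2$ has no ergodic area-preserving flow. Every time-$t$ map of a weakly mixing flow with $t\neq0$ is weakly mixing, so we also obtain the following.

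**Corollary.** *Every such $M$ carries analytic $\mu$-preserving diffeomorphisms, arbitrarily close to the identity, that are weakly mixing, hence ergodic and topologically transitive.*

Our flows have fixed points in general. We make no claim about minimality or unique ergodicity.

**Method.** Deng, Huang, Kutzschebauch and Wold [DHKW, Theorems 3.1 and 3.5] compose flows of complete real holomorphic vector fields to approximate a real diffeomorphism, while staying close to the identity on a large complex set. Lemma 4.1 is an equivariant form of this idea; see also [BT, Be1]. As in [Be2], closeness to the identity lets us glue the automorphism into a manifold on which it does not act. This gives an analytic Anosov–Katok scheme for flows on a model manifold, usually a sphere.

A volume-preserving flow is a closed $(n-1)$-form, and forms pull back under arbitrary analytic maps. We therefore construct an analytic branched covering from $M$ to the model (§3). We then run the scheme so that the pulled-back flow is weakly mixing (§§4–6).

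We use freely the Grauert–Morrey theorem [Gr] and its standard consequences. Smooth maps and bundle isomorphisms can be approximated by analytic ones, and diffeomorphic closed analytic manifolds are analytically diffeomorphic.

## 2. The models

If $M$ is orientable, put $\widetilde M=M$ and $G=\{1\}$. Otherwise let $\widetilde M$ be the orientation cover, with deck group $G=\{1,\tau\}$. In both cases $\widetilde M$ is connected.

The model is
$$X=S^n=\{(z_1,z_2,x)\in\mathbb C\times\mathbb C\times\mathbb R^{n-3}:|z_1|^2+|z_2|^2+|x|^2=1\},$$
except when $M$ is a nonorientable 3-manifold. In that case it is
$$X=S^2\times S^1=\{(z_1,z_2,x_1):|z_1|^2+x_1^2=1,\ |z_2|^2=1\}.$$
In the nonorientable cases $\tau$ acts on $X$ by changing the signs of $z_1$ and $x_1$. It reverses orientation, and its fixed set is empty or has codimension three.

**Theorem B.** *There are a $G$-equivariant analytic map $\Psi:\widetilde M\to X$ and an analytic immersion $i:Z\to\widetilde M$ of a closed $(n-2)$-manifold such that the critical set of $\Psi$ is $i(Z)$, and $\Psi\circ i$ is an immersion on a dense open subset of $Z$.*

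## 3. Proof of Theorem B

### 3.1. Divisors

A *divisor* is a self-transverse smooth immersion $i:Z\to M$ of a closed $(n-2)$-manifold, with a locally constant integer weight $k\ge2$ on $Z$. Let $M_r$ be the submanifold of points with exactly $r$ preimages. The sets $M_{\ge r}=\bigcup_{s\ge r}M_s$ are compact.

Consider charts with values in some $\mathbb C^s\times\mathbb R^{n-2s}$ in which the branches of $i$ are the subspaces $z_j=0$. Near a point of $M_r$, write such a chart as $(z,u)$, where $z\in\mathbb C^r$ consists of the complex coordinates that vanish at the point. An atlas of such charts is *adapted* if near each point its transition maps have the form
$$(z,u)\mapsto(A(u)z,f(u)),\qquad A(u)\in O(2)\wr S_r .$$

**Lemma 3.1.** *Every divisor has an adapted atlas. Every maximal adapted atlas contains an analytic subatlas.*

*Proof.* We use descending induction on $r$. The normal bundle $\nu$ of $M_r$ is locally the sum of the normal bundles of the $r$ branches. Adapted charts along $M_r$ are determined by three data:

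- metrics on these summands;
- a germ of retraction $\pi$ onto $M_r$;
- a germ of section $z$ of $\pi^*\nu$ whose $j$-th component vanishes on the $j$-th branch and whose normal derivative is the identity.

An adapted atlas near $M_{\ge r+1}$ supplies these data near the ends of $M_r$. After shrinking that neighbourhood, extend $\pi$ by the relative tubular neighbourhood theorem. The other data satisfy convex conditions and extend by a partition of unity. This proves the first assertion.

An analytic subatlas near $M_{\ge r+1}$ gives analytic structures on $M_r$ and on the $O(2)\wr S_r$-bundle $\nu$ near the ends of $M_r$. After shrinking, these extend over $M_r$. Indeed, choose arbitrary global analytic structures, and approximate the identity from the old structures to the new ones by an analytic isomorphism. Patch it with the identity to a smooth automorphism, and pull back the global structures. Analytic coordinates and frames on $M_r$ now extend the analytic subatlas. ∎

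In an adapted chart put
$$\varpi(z,u)=(z_1^{k_1},\dots,z_r^{k_r},u),$$
where the $k_j$ are the weights. Transition maps descend through $\varpi$. Hence the bundles $\varpi^*T(\mathbb C^r\times\mathbb R^{n-2r})$ glue to a rank $n$ bundle $T'$ on $M$, with a morphism $d\varpi:TM\to T'$.

Call a map to an $n$-manifold *standard* if it is locally $\varpi$ followed by a local diffeomorphism. The differential of a standard map $\Psi$ factors as $d'\Psi\circ d\varpi$, with $d'\Psi$ a fibrewise isomorphism on $T'$.

### 3.2. Choosing the divisor

The next proof adapts the transfer argument in the splitting theorems of Segal and Becker [Se, Bec].

**Lemma 3.2.** *Every class in $KO(M)$ of rank zero with $w_1=0$ equals $T'-TM$ for some divisor.*

*Proof.* **Step 1: direct images.** Let $e:Y\to N$ be a local diffeomorphism into a closed manifold. Let $\kappa=[A,B;\phi]\in KO_c(Y)$, where $\phi:A\to B$ is invertible off a compact set $C$. Our sign convention is $\kappa=B-A$.

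Choose a compact neighbourhood $C'$ of $C$, a bundle $F$ on $N$, and an injection $\iota:A\to e^*F$ over $C'$. We require that the spaces $\iota(A_y)$, $y\in C'\cap e^{-1}(x)$, are independent for each $x$. Such an $\iota$ is obtained from a partition of unity subordinate to trivializing open sets on which $e$ is injective. Put
$$F'_x=\Big(F_x\oplus\bigoplus_{y\in C'\cap e^{-1}(x)}B_y\Big)\Big/\big\langle\iota a-\phi a: a\in A_y\big\rangle .$$
Points $y\notin C$ can be omitted without changing the quotient, so $F'$ is a vector bundle. Define $e_!\kappa=F'-F$.

Two choices of $\iota$ are joined by the path $(\cos t\,\iota_1,\sin t\,\iota_2)$. Applying the construction over $N\times[0,1]$ shows that $e_!$ is well defined and invariant under homotopies of $e$ through local diffeomorphisms. It is $KO(N)$-linear, and for an open embedding it is extension by zero.

Moreover, $e_!$ is pullback by the stable Pontryagin–Thom map $N_+\to Y^+$. To see this, choose an embedding $j:Y\to\mathbb R^{8l}$ and a Bott class $b$ supported in a tiny ball. The maps $(y,v)\mapsto(e(y),v+tj(y))$ are local diffeomorphisms into $N\times S^{8l}$. At $t=0$ the direct image of $\kappa\boxtimes b$ is $e_!\kappa\boxtimes b$. At $t=1$ the map is injective near the support, so the direct image is pullback by the collapse map.

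**Step 2: the realizable classes.** Let $\rho_k$ be the two-dimensional representation of $O(2)$ that multiplies rotation angles by $k$. Thus $\rho_0=1+\det$. On the total space of the universal plane bundle $L$, the morphism $\zeta\mapsto kz^{k-1}\zeta$ from $L$ to $\rho_k(L)$ defines a class $\kappa_k\in\widetilde{KO}(MO(2))$. Its restriction to the zero section is $\rho_k-\rho_1$.

For a closed manifold $N$, let $\mathcal R(N)\subset KO(N)$ be the group of finite sums $\sum_{k\ge2}f_k^*\kappa_k$, where the $f_k:N_+\to MO(2)$ are stable maps. These groups are preserved by pullback under stable maps. By Step 1 they are preserved by direct image under finite coverings. Their elements have rank zero and $w_1=0$, because $MO(2)$ has no cells of dimension one and only its base point in dimension zero.

An adapted atlas extends $i$ to a local diffeomorphism $e$ from a small normal disc bundle into $M$. In Step 1 take $F=TM$, let $\iota$ be the vertical derivative of $e$, and use $\kappa_k$ on the components of weight $k$. In adapted charts one sees that $F'=T'$. Thus
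$$T'-TM=\sum_k f_k^*\kappa_k,$$
where $f_k$ is the Pontryagin–Thom map of the weight $k$ part of the divisor.

Every stable map $M_+\to MO(2)$ comes from a codimension two immersion [We, KS]. A finite union of immersions can be made self-transverse by a small perturbation. So every element of $\mathcal R(M)$ is of the form $T'-TM$.

**Step 3: all classes occur.** For a bundle $\xi$ of rank $r$ put $\bar\xi=\xi-\det\xi-(r-1)$. It suffices to prove that $\bar\xi\in\mathcal R(N)$ for all $N$ and $\xi$. We use induction on $r$, the case $r\le1$ being trivial.

Let $r=2$ and write $\rho_k=\rho_k(\xi)$. We have
$$\rho_{k+2}-2\rho_{k+1}+\rho_k=(\rho_1-2)\rho_{k+1},$$
and $\rho_1-2$ is nilpotent in $KO(N)$. Hence $\sum_k(-1)^k\binom{2l}{k}(\rho_k-\rho_1)=0$ for large $l$. This expresses $\bar\xi=\rho_1-\rho_0$ as an integer combination of the classes $\rho_k-\rho_1\in\mathcal R(N)$ with $k\ge2$.

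Since
$$\overline{\xi\oplus\xi'}-\bar\xi-\bar\xi'=\overline{\det\xi\oplus\det\xi'},$$
it follows that $\xi\mapsto\bar\xi$ is additive modulo $\mathcal R(N)$.

Let $r\ge3$. Adding a trivial line if necessary, assume $\xi$ has rank $2m$, where $m=\lceil r/2\rceil<r$. Let $p:N'\to N$ be the bundle of unordered orthogonal decompositions of $\xi$ into $m$ planes. Its fibre is the quotient of $O(2m)$ by the normalizer of a maximal torus, which has Euler characteristic one.

We have $p^*\xi=\pi_!\eta$, where $\pi$ is an $m$-sheeted covering of $N'$ and $\eta$ is a plane bundle. Also $\pi_!\bar\eta\in\mathcal R(N')$, so this class has trivial determinant. Therefore
$$p^*\bar\xi=\pi_!\bar\eta+\overline{\pi_!1\oplus\pi_!\det\eta}.$$
This belongs to $\mathcal R(N')$, by additivity and the induction hypothesis in rank $m$.

The Becker–Gottlieb transfer [BG] is a stable map $t:N_+\to N'_+$ such that $p\circ t$ acts on homology as multiplication by the Euler characteristic of the fibre. So $p\circ t$ is a stable equivalence. Since $(p\circ t)^*\bar\xi\in\mathcal R(N)$, we get $\bar\xi\in\mathcal R(N)$. ∎

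### 3.3. A smooth branched covering

We use two h-principles.

**(H1)** For an open, diffeomorphism-invariant differential relation, a formal solution can be made holonomic near a subpolyhedron of positive codimension. The homotopy can be taken fixed near a closed set where the solution is already holonomic (Gromov; see [EM2, §7.2]).

**(H2)** A formal local diffeomorphism between $n$-manifolds that is holonomic near a closed set can be replaced, relative to that set, by a wrinkled map [EM1]. Such a map is a local diffeomorphism outside disjoint open sets, on each of which it is equivalent to
$$w(y,t)=\big(y,\ t^3+3(|y|^2-1)t\big)$$
near the closed unit ball $\mathbb D\subset\mathbb R^{n-1}\times\mathbb R$.

The following lemma trades a negatively oriented disc for its complement, as in Alexander's construction [Al].

**Lemma 3.3.** *A wrinkle of a map to $S^n$ can be replaced, inside an arbitrarily small neighbourhood of $\mathbb D$, by a standard map whose divisor is an embedded $S^{n-2}$ of weight two.*

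*Proof.* The set $w(\mathbb D)$ is star-shaped. By the disc theorem, the target chart near it extends to a diffeomorphism of $S^n=\mathbb R^n\cup\{\infty\}$. So we may work with $w$ itself.

Modify $w$ away from $\mathbb D$ to a map $\hat w(y,t)=(y,\hat w_y(t))$ that is odd in $t$, equals the identity outside a compact set, and satisfies $\partial_t\hat w_y>0$ off $\mathbb D$. Let $p:S^n\to S^n$ be the standard double cover branched over $C=\{|y|=1,\ t=0\}$. The set $S^n\setminus\mathbb D$ is simply connected, and its image under $\hat w$ misses $C$. Hence $\hat w=p\circ\tilde w$ on it, for a local diffeomorphism $\tilde w$.

The map $\tilde w$ is injective. On a vertical line with $|y|\ge1$, already $\hat w$ is injective. A vertical line with $|y|<1$, closed up at $\infty$, links $C$ once. Its two lifts are arcs joining the two preimages of $\infty$ in opposite directions. The two rays of the line outside $\mathbb D$ therefore go injectively into different lifts.

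Let $\mathbb D'$ be a slightly larger open ball. By the disc theorem, $\tilde w|_{S^n\setminus\mathbb D'}$ extends to a diffeomorphism $\Phi$ of $S^n$. Replace $w$ on $\mathbb D'$ by $p\circ\Phi$. ∎

**Lemma 3.4.** *For some divisor and adapted atlas on $M$, lifted to $\widetilde M$, there is a smooth equivariant standard map $\widetilde M\to X$.*

*Proof.* Every closed nonorientable 3-manifold is a branched covering of $\mathbb{RP}^2\times S^1$, branched over a simple closed curve [BE]. Make the curve smooth and pull back the smooth structure, taking roots of normal coordinates along the branch curve. Smooth structures on 3-manifolds are unique up to diffeomorphism. Passing to orientation covers proves this case.

Now let $X=S^n$, and consider the flat bundle $V=(\widetilde M\times\mathbb R^{n+1})/G$. We need a section of its sphere bundle $S(V)$ that is standard in flat local trivializations.

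Since $w_1(V)=w_1(M)$, Lemma 3.2 gives a divisor with $T'+1=V$ in $KO(M)$. The rank exceeds $n$, so $T'\oplus\mathbb R\cong V$. This gives a *formal solution*: a section $s$ of $S(V)$ and an isomorphism from $T'$ to the vertical tangent bundle along $s$. Call it holonomic where $s$ is standard and the isomorphism is $d's$.

Suppose it is holonomic near $M_{\ge r+1}$, with $r\ge1$. A neighbourhood of $M_r$ is identified with a neighbourhood of the zero section of $\nu$. There $\varpi$ is a globally defined map to the bundle $\nu'$ obtained by replacing each local summand $L_j$ by $\rho_{k_j}(L_j)$.

Along $M_r$ we have $T'=T\nu'$. So we obtain a formal local diffeomorphism near the zero section of $\nu'$, and it can be taken holonomic near the ends of $M_r$, where $s$ factors through $\varpi$. Apply (H1) and compose with $\varpi$. This gives a holonomic germ along $M_{\ge r}$ whose restriction to $M_{\ge r}$ is homotopic to the given formal solution. By homotopy extension it extends to a global formal solution.

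By induction the solution becomes holonomic near $i(Z)$. Triangulate the complement of a small regular neighbourhood of $i(Z)$, and apply (H1) near the $(n-1)$-skeleton. On each $n$-simplex $V$ is trivial as a flat bundle. Apply (H2) there, relative to the boundary, and then Lemma 3.3. ∎

### 3.4. Making the map analytic

Let $\Psi_0$ be the map from Lemma 3.4. Give $M$ an analytic adapted atlas by Lemma 3.1. By uniqueness of analytic structures it suffices to prove Theorem B for this one.

Complexify $\widetilde M$, so that $z_j$ and $\bar z_j$ become independent coordinates $z_j,z_j^*$. Let $\mathcal O'$ be the sheaf of holomorphic functions satisfying
$$\partial_{z_j}^af|_{z_j=0}=0,\qquad \partial_{z_j^*}^af|_{z_j^*=0}=0\qquad(0<a<k_j).$$
Adapted transition maps preserve these conditions. So $\mathcal O'$ is defined on a small conjugation-invariant Stein neighbourhood $U$ of $\widetilde M$.

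The ringed space $(U,\mathcal O')$ is a reduced complex space. Locally it is the product of a manifold and monomial curves $t\mapsto(t^k,\dots,t^{2k-1})$. Its normalization is $U$, and a reduced complex space with Stein normalization is Stein [Na].

Cartan's Theorem B and compactness give finitely many global sections $\phi=(\phi_1,\dots,\phi_l)$ of $\mathcal O'$ that separate the points of $\widetilde M$ and locally embed $(U,\mathcal O')$ at each of them. Taking real and imaginary parts, we may assume that they are real on $\widetilde M$.

The real components of $\varpi$ are local sections of $\mathcal O'$, so they are locally analytic functions of $\phi$. A partition of unity then gives $\Psi_0=F\circ\phi$, where $F$ is a smooth map from $\mathbb R^l$ to the Euclidean space containing $X$. Approximate $F$ in $C^1$ near $\phi(\widetilde M)$ by a polynomial $F_1$. Average $F_1\circ\phi$ over $G$, and project to $X$ by the nearest point retraction. Call the resulting equivariant analytic map $\Psi$.

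By the definition of $\mathcal O'$, we have $d\phi=d'\phi\circ d\varpi$ with $d'\phi$ continuous on $T'$. Hence $d\Psi=d'\Psi\circ d\varpi$, where $d'\Psi$ is uniformly close to $d'\Psi_0$ and is therefore invertible. So the critical set of $\Psi$ is the lifted divisor, and $\Psi\circ i$ is an immersion away from the multiple points. This proves Theorem B. ∎

## 4. Holomorphic approximation of conjugacies

### 4.1. Coordinates

Let $\mathbb T=\mathbb R/\mathbb Z$. The torus $\mathbb T^2$ acts on $X$ by rotating $z_j=\sqrt{s_j}\,e^{2\pi i\theta_j}$, and this action commutes with $G$. Put $g=s_1s_2$. On $S^n$ put $y=(x,s_1-s_2)$, and on $S^2\times S^1$ put $y=x_1$. Then $g$ is a polynomial in $y$, and
$$P:=\{g>0\}\subset X\quad\text{is identified with}\quad\mathbb T^2\times\Omega .$$
Here $\Omega\subset\mathbb R^{n-2}$ is the convex domain $\{(x,t):|t|<1-|x|^2\}$, respectively $(-1,1)$. The set $X\setminus P$ has codimension two. Write $T_y=\mathbb T^2\times\{y\}$.

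In these coordinates $\tau(\theta,y)=(\theta+(\tfrac12,0),Ry)$, where $R$ changes the sign of $y_1$. Let $\epsilon_l=\pm1$ be the diagonal entries of $R$. Conditions involving $\tau$ or $R$ are omitted when $G$ is trivial.

Normalize the standard volume form $\omega$ of $X$ so that $\omega=d\theta_1\,d\theta_2\,dy$ on $P$. Identify $\xi\in\mathbb R^2$ with the corresponding vector field of the torus action. Put $\beta_\xi=\iota_\xi\omega$. This is a closed $(n-1)$-form with $\tau^*\beta_\xi=-\beta_\xi$.

Let $X_{\mathbb C}$ be the affine complexification of $X$, which is a quadric or a product of two quadrics. Let $K$ be its intersection with the closed ball of radius two. The objects $g,\omega,\beta_\xi$ are holomorphic on $X_{\mathbb C}$. For complex objects, *equivariant* and *invariant* will refer to both $G$ and complex conjugation.

Put
$$D=\{\operatorname{Re}g\le0\}\subset X_{\mathbb C},\qquad P_{\mathbb C}=(\mathbb C/\mathbb Z)^2\times\mathbb C^{n-2}.$$
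Let $\bar P$ be the quotient of $P_{\mathbb C}$ by the translation $\theta\mapsto\theta+(\frac12,\frac12)$. Let $z_2^*$ be the holomorphic extension of $\bar z_2$. The polynomials $y$ and the formulas
$$e^{2\pi i(\theta_1+\theta_2)}=z_1z_2/\sqrt g,\qquad e^{2\pi i(\theta_1-\theta_2)}=z_1z_2^*/\sqrt g$$
define an equivariant local biholomorphism $E:X_{\mathbb C}\setminus D\to\bar P$. It respects $g$, $\omega$ and $\beta_\xi$.

Fix coprime **odd** integers $p,q$. Choose integral coordinates $(\psi,\varphi)$ on $\mathbb T^2$ with $\varphi=q\theta_1-p\theta_2$ and $\partial_\psi=(p,q)$. The translation defining $\bar P$ is $\psi\mapsto\psi+\frac12$. The involution $\tau$ translates $\psi$ and sends $(\varphi,y)$ to $(\varphi+\frac12,Ry)$.

For a function $F(\varphi,y)$ put
$$V_l(F)=F_{y_l}\partial_\varphi-F_\varphi\partial_{y_l}.$$
Let $\mathcal G_{p,q}$ be the group generated by the flows of the fields
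$$a(y)\partial_\varphi+\sum_lV_l(F_l),\qquad a\circ R=a,\quad F_l\circ\tau=\epsilon_lF_l,\tag{1}$$
where $a$ and the $F_l$ are smooth and compactly supported in $P$. Its elements preserve $\psi$, $\omega$ and $\beta_{(p,q)}$, and commute with $G$. We extend them by the identity to $X$.

### 4.2. Approximation by real automorphisms

**Lemma 4.1.** *For $h\in\mathcal G_{p,q}$ there are $\delta_0>0$ and equivariant holomorphic automorphisms $\Phi_j$ of $P_{\mathbb C}$, preserving $\omega$ and commuting with translations in $\psi$, such that*

- *$\Phi_j\to h$ locally uniformly on $P$;*
- *$\Phi_j\to\mathrm{id}$ locally uniformly on $\{\operatorname{Re}g<\delta_0\}\subset P_{\mathbb C}$.*

*Proof.* The conclusion is stable under composition. So let $h$ be the time-one map of a field $W$ of the form (1), with data supported in $\{g>3\delta_0\}$. Let $\chi$ be a smooth function on $\mathbb R$, equal to $0$ below $2\delta_0$ and to $1$ above $3\delta_0$.

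Let $F$ be one of the data, so that $F=\chi(g)F$. Approximate $F$ in $C^1(\mathbb T\times\bar\Omega)$ by a real polynomial $F'$ in $y,\cos2\pi\varphi,\sin2\pi\varphi$ with the same symmetry.

Next apply Mergelyan's theorem to $\chi'$, extended by zero, on
$$\{|\zeta|\le C,\ \operatorname{Re}\zeta\le\delta_0\}\cup[0,1],$$
with $C$ large. Symmetrizing and integrating gives a real polynomial $\chi_1$ that approximates $\chi$, together with its derivative, on this set. Since $\chi_1$ is chosen after $F'$, the function $\chi_1(g)F'$ can be made $C^1$-close to $F$ on $P$ and $C^1$-small on any given compact subset of $\{\operatorname{Re}g<\delta_0\}$.

We obtain fields $W_j$ of the form (1), with real polynomial data, that converge to $W$ on $P$ and to $0$ on $\{\operatorname{Re}g<\delta_0\}$. By Gronwall's inequality their time-one maps have the two required limits.

Call a field a *shear* if it is $a(y)\partial_\varphi$, or $V_l(F)$ with $F$ independent of $\varphi$ or of $y_l$, with real polynomial data having the symmetries in (1). Shears are complete, and their real-time flows have all the required invariance properties. We claim that $W_j$ lies in the real Lie algebra generated by shears.

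Up to sign, $[V_l(F),V_l(F')]=V_l(\{F,F'\})$, where $\{F,F'\}=F_\varphi F'_{y_l}-F_{y_l}F'_\varphi$. It suffices to treat $F=c(\varphi)\,m\,y_l^k$. Here $m$ is a monomial in the other variables, and $c$ is a sine or cosine of nonzero frequency. Write $\hat c$ for the primitive of $c$ with mean zero. Then
$$F=\{\hat c\,m,\ y_l^{k+1}/(k+1)\}.$$
Both entries have the required symmetry unless $\epsilon_l=-1$, the frequency is even and $k$ is odd. In that case $c$ is a linear combination of products $c_1c_2$ of functions of odd frequency, and
$$c_1c_2\,m\,y_l^k=\{\hat c_1m,\ c_2\,y_l^{k+1}/(k+1)\}.$$
The second entry is covered by the previous case. This proves the claim.

By the product and commutator formulas for flows, the time-one map of $W_j$ is a limit of compositions of real-time flows of shears, uniformly on compact sets where it is defined. A diagonal sequence gives $\Phi_j$. ∎

### 4.3. Gluing

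Call an orientation-preserving, $G$-equivariant analytic diffeomorphism $H$ of $X$ *admissible* if the following data exist:

- an invariant open set $U\supset K$;
- invariant sets $S\subset O\subset U$, with $S$ closed in $U$ and $O$ open;
- equivariant holomorphic maps $a:O\to X_{\mathbb C}$ and $e:U\setminus S\to\bar P$, with $a$ injective.

They must satisfy
$$S=a^{-1}(D),\qquad e=E\circ a\ \text{ on }O\setminus S,$$
$$a=H\ \text{ on }X\cap O,\qquad e=E\circ H\ \text{ on }X\setminus S.$$

The identity is admissible. If $H$ is admissible, then $H^*\omega$, $g\circ H$ and **all** the forms $H^*\beta_\xi$ extend holomorphically to $U$, by pulling back with $a$ and $e$. Admissibility is preserved by precomposition with the short-time flow of a $G$-invariant real polynomial vector field on $X$.

We use Forstnerič's splitting lemma [Fo, Theorem 4.1]. Let $A_0,A_1$ be compact sets in a complex manifold. Suppose their union has a basis of Stein neighbourhoods, and $\overline{A_0\setminus A_1}\cap\overline{A_1\setminus A_0}=\emptyset$. Then every injective holomorphic map $\gamma$ close enough to the identity on a fixed neighbourhood of $A_0\cap A_1$ satisfies $\gamma\circ\alpha_1=\alpha_0$ near $A_0\cap A_1$. Here $\alpha_l$ is injective and holomorphic on a fixed neighbourhood of $A_l$, and tends to the identity as $\gamma$ does.

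**Proposition 4.2.** *Let $H$ be admissible and $h\in\mathcal G_{p,q}$. There are admissible $H_j$ such that $H_j\to h\circ H$ uniformly on $X$, and*
$$H_j^*\beta_{(p,q)}\to H^*\beta_{(p,q)},\qquad H_j^*\omega\to H^*\omega\qquad\text{uniformly on }K.$$

*Proof.* Take $\Phi_j$ and $\delta_0$ from Lemma 4.1. The $\Phi_j$ descend to $\bar P$. Let $I$ be the holomorphic extension of $g\circ H$.

Choose a compact invariant neighbourhood $N\subset O$ of $S\cap K$ in $K$. On its boundary in $K$ we have $\operatorname{Re}I>0$. Choose $0<\delta<\delta_0/5$ with $\operatorname{Re}I>5\delta$ on that boundary. Put
$$A_0=N\cap\{\operatorname{Re}I\le3\delta\},\qquad A_1=K\setminus\big(N\cap\{\operatorname{Re}I<2\delta\}\big).$$
These sets have union $K$ and satisfy the hypotheses of the splitting lemma. Also $A_1\cap S=\emptyset$.

Near $C=A_0\cap A_1$, the map $e=E\circ a$ is a local biholomorphism into $\{\operatorname{Re}g<\delta_0\}$. So for large $j$ there is a unique map $\gamma_j$ close to the identity, on a fixed neighbourhood of $C$, with
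$$e\circ\gamma_j=\Phi_j\circ e.$$
It is injective and equivariant, and $\gamma_j\to\mathrm{id}$. Split it as $\gamma_j\circ\alpha_1=\alpha_0$, where we suppress the index $j$ on $\alpha_l$.

We may take the $\alpha_l$ equivariant. Indeed, regard $F_l=\alpha_l^{-1}$ as maps into the ambient vector space. They satisfy the linear relation $F_0\circ\gamma_j=F_1$. This relation survives averaging over $G$ and conjugation. It also survives composition with the equivariant local retraction onto $X_{\mathbb C}$, given on each quadric by $v\mapsto v/\sqrt{v\cdot v}$. Invert the resulting maps on slightly smaller fixed neighbourhoods.

Take small invariant open neighbourhoods $A_l'$ of $A_l$. Put
$$U'=A_0'\cup A_1',\qquad O'=A_0',\qquad a_j=a\circ\alpha_0,\qquad S_j=a_j^{-1}(D).$$
For large $j$ we have $\operatorname{Re}(g\circ a_j)>\delta$ on $A_0'\cap A_1'$. Hence $S_j$ misses $A_1'$ and is closed in $U'$. Define
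$$e_j=E\circ a_j\ \text{ on }A_0'\setminus S_j,\qquad e_j=\Phi_j\circ e\circ\alpha_1\ \text{ on }A_1'.$$
The two definitions agree on the overlap.

Likewise put $H_j=H\circ\alpha_0$ on $X\cap A_0'$, and $H_j=\Phi_j\circ H\circ\alpha_1$ on $X\cap A_1'$. The second formula takes values in $P$ for large $j$. On the overlap both formulas lift $e_j$ through $E$ and are close to $H$, so they agree.

Since $h$ is the identity where $g<\delta_0$, we have $H_j\to h\circ H$ uniformly. Each $H_j$ is a local diffeomorphism of degree one, hence a diffeomorphism, and it is admissible.

Finally, $\Phi_j$ preserves $\beta_{(p,q)}$. Therefore $H_j^*\beta_{(p,q)}=\alpha_l^*H^*\beta_{(p,q)}$ on $A_l'$, and the same holds for $\omega$. Since $\alpha_l\to\mathrm{id}$, the Cauchy estimates give convergence on $K$. ∎

## 5. The smooth conjugacy

We now choose a conjugacy for which most tori are equidistributed and have connected preimage under the branched covering.

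Let $B\subset X$ be a $G$-invariant set that is the image of a closed $(n-2)$-manifold under an analytic map. Fix a connected finite covering of $P\setminus B$. Assume the following general position condition.

**(GP)** Outside a closed subanalytic set $B^s$ of dimension at most $n-3$, the set $B\cap P$ is a codimension two submanifold, nowhere tangent to $\partial_\psi$, on which $d\varphi\ne0$.

Call a map $u:\mathbb T^2\to P$ *full* if there are finitely many loops in $\mathbb T^2\setminus u^{-1}(B)$, with a common base point, whose images generate the monodromy group of the covering. This condition is $C^0$-open. By Sard's theorem, for every diffeomorphism $f$ of $P$ and almost every $y$, the set $f(T_y)\cap B$ is finite.

**Proposition 5.1.** *Let $w$ be continuous on $X$ with $\int w\,\omega=0$, and let $\varepsilon>0$. There is $f\in\mathcal G_{p,q}$ such that*

1. $\displaystyle\int_\Omega\Big|\int_{\mathbb T^2}w(f(\theta,y))\,d\theta\Big|\,dy<\varepsilon$;
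2. *$f|_{T_y}$ is full for all $y$ outside a set of measure less than $\varepsilon$.*

*Proof.* The *degree* of a loop in $P$ is its winding number in $\varphi$. Call a finite family of degree zero loops in $P\setminus B$ with a common base point *rich* if their monodromies generate the monodromies of all degree zero loops. Rich families exist because the covering is finite. A rich family together with any loop of degree one generates the whole monodromy group.

We construct $f=f_1\circ f_2\circ f_3$.

**Step 1: one torus carries a rich family.** Call a smooth map $b:\mathbb T\to\Omega$ *allowed* if it has mean zero and $b(\varphi+\frac12)=Rb(\varphi)$. Write $\Gamma_b$ for the torus $\{y=b(\varphi)\}$. By parametric transversality there is an allowed $b_0$ with $\Gamma_{b_0}\cap B$ finite. Choose a rich family based at a point of $\Gamma_{b_0}\setminus B$.

For a loop $(\psi(t),\varphi(t),y(t))$ in this family, consider the homotopy
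$$(s,t)\mapsto\big(\psi(t),\ \varphi(t),\ (1-s)b_0(\varphi(t))+s\,y(t)\big).$$
After a small perturbation of the loop, this homotopy misses $B^s$ and meets $B$ transversally in finitely many interior points. Thus the loop is a product of a loop in $\Gamma_{b_0}\setminus B$ and of lassos, which are joined to the base point within $\Gamma_{b_0}\setminus B$. Each lasso runs up a line $t=\mathrm{const}$, with small detours around earlier intersection points, circles $B$ once, and returns.

Such a line lies in a slice $\{\varphi=\varphi_0\}$. By (GP) the slice is transverse to $B$ at the points concerned. So the lasso can be pushed into the slice. Since $\partial_\psi$ is not tangent to $B$, its small circle can be taken to bound a rectangle spanned by $\partial_\psi$ and a direction in $\Omega$. The lasso is then the image of a loop in a cylinder
$$(\psi,s)\mapsto(\psi,\varphi_0,c(s)),$$
where $c$ is a path in $\Omega$ starting at $b_0(\varphi_0)$.

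The slice has dimension $n-1$ and meets $B$ in dimension at most $n-3$. After perturbing $c$, the path $s\mapsto(\psi,\varphi_0,c(s))$ therefore misses $B$ for all but countably many $\psi$.

Form a closed curve $\ell$ in $\mathbb T\times\Omega$ by following the graph of $b_0$ and running out and back along each of these finitely many paths and their $G$-images. The parametrized torus $\mathbb T_\psi\times\ell$ carries all the lassos. Up to homotopy in $P\setminus B$, it also carries every path in $\Gamma_{b_0}\setminus B$: whenever the path crosses one of the slices, insert the out-and-back excursion at a generic constant $\psi$. Hence this torus carries a rich family.

Spread each excursion over a very short $\varphi$-interval, symmetrically, then smooth and subtract the small mean. This gives an allowed $b$ whose graph, suitably parametrized, is as close to $\ell$ as we wish. So $\Gamma_b$ carries a rich family.

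Let $\hat b_l$ be the primitive of $b_l$ with mean zero. Let $\chi$ be an $R$-invariant cutoff in $\Omega$, equal to one near the convex hull of $\{0\}\cup b(\mathbb T)$. The time-one map $f_1$ of $\sum_lV_l(-\hat b_l\chi)$ lies in $\mathcal G_{p,q}$ and sends $T_0$ to $\Gamma_b$.

Our loops have degree zero, so they lift to a bounded part of the infinite cyclic cover of $T_0$. Consequently there are $L\in\mathbb N$ and $r>0$, with $\{|y|\le2r\}\subset\Omega$, such that:

$(*)$ If a path $c:[0,L]\to\mathbb T\times\Omega$ stays within $2r$ of $t\mapsto(t,0)$, then the cylinder $(\psi,t)\mapsto f_1(\psi,c(t))$ carries a rich family.

**Step 2: equidistribution.** From now on we work on $\mathbb T\times\Omega$, and call the circles $\mathbb T\times\{y\}$ *rows*. Given finitely many continuous functions $u$ on $\mathbb T\times\bar\Omega$, there is $f_3\in\mathcal G_{p,q}$ such that each function
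$$y\mapsto\int_{\mathbb T}u(f_3(\varphi,y))\,d\varphi$$
is arbitrarily close in $L^1(\Omega)$ to the mean of $u$. This is the usual Anosov–Katok permutation argument, which we recall.

Fill most of $\Omega$ by $m$ small grid cubes, connected through their faces. Divide $(0,\frac12)$ into equal intervals $I_1,I_2,\dots$, whose number is a large multiple of $m$. Permute the $m$ boxes over $I_j$ by the $j$-th power of an $m$-cycle. Most rows then visit all cubes equally often over every block of $m$ intervals.

It remains to realize these permutations up to arbitrarily small measure, and it suffices to exchange two boxes adjacent in a direction $y_l$. In the $(\varphi,y_l)$-plane take a compactly supported Hamiltonian flow in the union of the two rectangles that performs a half-turn on most of it. Cut off the Hamiltonian in the other variables. This gives a field $V_l(F)$ that makes the exchange. Over $(\frac12,1)$ use the $\tau$-images of these fields, or their translates if $G$ is trivial.

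Apply this to three functions. One is the $\psi$-average $w_1$ of $w\circ f_1$, which has mean zero. The other two are nonnegative bump functions supported in $\{|y|<r/2\}$ and in $\{|y|>r\}$. We obtain $f_3$ with
$$\int_\Omega\Big|\int_{\mathbb T}w_1\circ f_3\,d\varphi\Big|\,dy<\varepsilon/2,$$
and such that, outside a set of $y$ of measure less than $\varepsilon/2$, the image of the row meets both $\{|y|<r/2\}$ and $\{|y|>r\}$.

**Step 3: most tori are full.** By the theorems of Sard and Fubini, there is $r'\in(r/2,r)$ such that almost every image row is transverse to $\{|y|=r'\}$. Put
$$f_2(\varphi,y)=\big(\varphi+(L+1)\chi_\eta(|y|),\ y\big).$$
Here $\chi_\eta$ is smooth, equals $1$ on $[0,r']$, vanishes on $[r'+\eta,\infty)$, and is strictly decreasing in between. Then $f_2\in\mathcal G_{p,q}$, and $f_2$ is the identity outside a thin shell. So assertion 1 holds for $f=f_1f_2f_3$ when $\eta$ is small.

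Consider an image row that crosses $\{|y|=r'\}$ transversally. For small $\eta$ it contains an arc that crosses the shell with $|y|$ monotone, and this arc shrinks to a point as $\eta\to0$. Its image under $f_2$ therefore contains, after reparametrization, a path as in $(*)$.

Thus, for small $\eta$, the torus $f(T_y)$ carries a rich family for all $y$ outside a set of measure less than $\varepsilon$. For almost every $y$ it meets $B$ in a finite set, so it also carries a loop of degree one with the same base point. This proves assertion 2. ∎

## 6. Proof of Theorem A

Take $\Psi$ from Theorem B and put $B_0=\Psi(i(Z))$. The Jacobian of $\Psi$ vanishes only in codimension two, so we can orient $\widetilde M$ to make it nonnegative. Over $X\setminus B_0$, the map $\Psi$ is a covering of some finite degree $d$. Preimages of subanalytic sets of codimension at least two again have codimension at least two. Hence the covering is connected, and stays connected when such a closed set is removed from the base.

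Lift $\mu$ to a positive volume form on $\widetilde M$, again written $\mu$. It satisfies $\tau^*\mu=-\mu$.

Let $\mathcal A$ be the closure, in the uniform norm on $K$, of
$$\{H^*\beta_\xi: H\text{ admissible},\ \xi\in\mathbb R^2\}.$$
This is a complete metric space. Its elements are holomorphic in the interior of $K$, so they restrict to closed analytic forms on $X$. For $\beta\in\mathcal A$ define $Y_\beta$ by
$$\iota_{Y_\beta}\mu=\Psi^*\beta .$$
The field $Y_\beta$ is analytic, $G$-invariant and preserves $\mu$. It depends continuously on $\beta$ in the $C^1$ topology.

Suppose $\beta=H^*\beta_\xi$. Off $i(Z)$, the field $Y_\beta$ is the lift of $\xi$ through $H\Psi$, multiplied by the positive function $(H\Psi)^*\omega/\mu$. Almost every orbit of $\xi$ misses $H(B_0)$. So the two flows on $\widetilde M$ have the same orbits off a null set.

For almost every $y$, the surface
$$\Sigma_y=(H\Psi)^{-1}\big(T_y\setminus H(B_0)\big)$$
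is a finite cover of a finitely punctured flat torus. Its components compactify to translation surfaces. By the theorem of Kerckhoff, Masur and Smillie [KMS], the linear flow on a connected compact translation surface is ergodic in almost every direction. Fubini's theorem gives:

$(**)$ For each admissible $H$ and almost every $\xi$, the lift of $\xi$ is ergodic on each component of $\Sigma_y$, for almost every $y$.

### 6.1. Ergodicity

**Proposition 6.1.** *The field $Y_\beta$ is ergodic for a residual set of $\beta\in\mathcal A$.*

*Proof.* Let $\eta$ be a continuous $n$-form on $\widetilde M$ with $\int\eta=0$, whose support misses $\Psi^{-1}(B_0)$. Let $\mathcal I$ be the invariant $\sigma$-algebra of $Y_\beta$, and put
$$\Delta_\eta(\beta)=\big\|\mathbb E(\eta/\mu\mid\mathcal I)\big\|_{L^1(\mu)}=2\sup_{A\in\mathcal I}\int_A\eta .$$
By the mean ergodic theorem, $\Delta_\eta$ is the infimum of the $L^1$ norms of the time averages of $\eta/\mu$. So it is upper semicontinuous. Countably many such functions $\eta/\mu$ are dense among the $L^1$ functions of mean zero. By Baire's theorem, it suffices to show that every nonempty open set $\mathcal U\subset\mathcal A$ contains forms with $\Delta_\eta$ arbitrarily small.

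Choose $H^*\beta_\xi\in\mathcal U$ with $\xi$ a multiple of $(p,q)$, where $p,q$ are odd and coprime. Such $\xi$ are dense in $\mathbb R^2$.

We may assume that $B=H(B_0)$ satisfies (GP). Indeed, put $\jmath=H\circ\Psi\circ i$. Each component of $Z$ contains a point where $\jmath$ is an immersion and whose image is not fixed by $\tau$. At points not fixed by $\tau$, the $G$-invariant polynomial vector fields on $X$ have arbitrary 1-jets. Precomposing $H$ with short-time flows of such fields, we arrange that neither of the analytic tensors
$$\jmath^*(g\,d\varphi),\qquad \xi\wedge\Lambda^{n-2}d\jmath$$
vanishes identically on any component of $Z$. Let $B^s$ be the union of the images of their zero sets and the singular set of $B$. It is subanalytic of dimension at most $n-3$, and (GP) holds.

Write $\eta=u\,(H\Psi)^*\omega$, with $u$ continuous, and put
$$w(x)=\sum_{H\Psi(m)=x}u(m).$$
The function $w$ is continuous on $X$, and $\int w\,\omega=0$. Apply Proposition 5.1 to $w$ and the covering $H\Psi$, obtaining $f$. Then apply Proposition 4.2 with $h=f^{-1}$, obtaining $H_j$.

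Define $u_j$ and $w_j$ in the same way, using $H_j$. Since $H_j^*\omega\to H^*\omega$ and $H\circ H_j^{-1}\to f$, we have $u_j\to u$ and $w_j\to w\circ f$ uniformly. Fullness is $C^0$-open. So for large $j$ the following hold:

- $H_j^*\beta_\xi\in\mathcal U$, and $\|u_j\|_\infty\le\|u\|_\infty+1$;
- $\int_\Omega\big|\int_{T_y}w_j\big|\,dy<\varepsilon$;
- the surfaces $\Sigma_y$ associated with $H_j$ are connected, outside a set of $y$ of measure less than $\varepsilon$.

Fix such a $j$. Choose $\xi'$ satisfying $(**)$ for $H_j$, so close to $\xi$ that $\beta'=H_j^*\beta_{\xi'}\in\mathcal U$. An invariant set of $Y_{\beta'}$ is null or conull in almost every connected $\Sigma_y$. Integrating over $y$ gives
$$\Delta_\eta(\beta')\le2\varepsilon+2d\,(\|u\|_\infty+1)\,\varepsilon .$$
Since $u$ does not depend on $\varepsilon$, this completes the proof. ∎

### 6.2. Weak mixing

Consider the real Banach space of functions that are continuous on $K$, holomorphic in its interior, and real and $G$-invariant on $X$. Let $\mathcal V$ be the open subset of functions that are positive on $X$.

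For $(\beta,v)$ in the Baire space $\mathcal A\times\mathcal V$, consider the analytic field $Y_\beta/(v\circ\Psi)$. It preserves the probability measure $\mu_v$ proportional to $(v\circ\Psi)\mu$. Time changes preserve ergodicity, so ergodic pairs are dense by Proposition 6.1.

For a continuous real function $u$ on $\widetilde M$, let $\sigma_u$ be its spectral measure for this flow. Put
$$U_u=\sigma_u(\{0\})^2-\Big(\int u\,d\mu_v\Big)^4,\qquad W_u=\sum_{\lambda\in\mathbb R}\sigma_u(\{\lambda\})^2-\Big(\int u\,d\mu_v\Big)^4 .$$
Both are nonnegative. Both are upper semicontinuous in $(\beta,v)$. Indeed, $\sigma_u(\{0\})$ is the infimum of the squared $L^2$ norms of the time averages of $u$. The sum in $W_u$ is the same quantity for $u\otimes u$ under the product flow.

The function $U_u$ vanishes at ergodic pairs. The flow is weakly mixing if $W_u=0$ for a countable dense set of $u$. So it suffices to show that $\{W_u<\varepsilon\}$ is dense.

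Every nonempty open set contains a pair $(H^*\beta_\xi,v)$ with $U_u<\varepsilon$. The function $I=g\circ H\circ\Psi$ is a first integral of its flow. It is analytic and nonconstant, so its level sets are null. Replace $v$ by
$$v_s=v\,(1+s\,g\circ H).$$
For small $s$, the new pair lies in the same open set and still has $U_u<\varepsilon$. The ergodic components do not change, and the speed on the component of $x$ is divided by $1+sI(x)$.

Let $\Lambda_x$ be the countable set of nonzero eigenvalues of that component at $s=0$. It depends measurably on $x$, as it consists of atoms of measurably varying spectral measures. If the new flow has a nonzero eigenvalue, then
$$\frac{1+sI(x)}{1+sI(x')}\in\{\lambda/\lambda':\lambda\in\Lambda_x,\ \lambda'\in\Lambda_{x'}\}$$
for a set of pairs $(x,x')$ of positive measure. For a fixed pair with $I(x)\ne I(x')$, this holds for only countably many $s$. By Fubini's theorem, for almost every small $s$ there is no nonzero eigenvalue. For these $s$ we have $W_u=U_u<\varepsilon$.

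Weak mixing is therefore residual in $\mathcal A\times\mathcal V$.

### 6.3. Entropy and the prescribed volume

By Pesin's formula, the entropy of the flow $\phi_t$ associated with $(\beta,v)$ is
$$\inf_{m\ge1}\frac1m\int\log\|\Lambda^\bullet D\phi_m\|\,d\mu_v,$$
where $\Lambda^\bullet$ denotes the action on the full exterior algebra. This is upper semicontinuous in $(\beta,v)$. It vanishes at the dense set of pairs $(H^*\beta_\xi,v)$, because those flows are time changes of families of translation flows on compact surfaces. So zero entropy is also residual.

Choose a pair with both properties. Its vector field is $G$-invariant and descends to $M$. The resulting analytic flow is weakly mixing, has zero entropy, and preserves a probability measure $\mu'$ with positive analytic density.

Finally, choose an analytic Riemannian metric with volume $\mu$, and write $\mu'=\rho\mu$. Solve $\Delta F=1-\rho$; the solution is analytic by elliptic regularity. The time-dependent analytic field $\nabla F/(1-t+t\rho)$ generates an analytic diffeomorphism taking $\mu$ to $\mu'$, by Moser's argument. Conjugating the flow by this diffeomorphism proves Theorem A. ∎
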